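\documentclass[11pt, reqno]{amsart}

\usepackage{amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{parskip}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ip}[2]{\langle #1, #2\rangle}
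\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Global Ishimori maps]{Global regularity of the critical Ishimori system:
sharp threshold and generic large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ishimori system, the integrable counterpart of the energy-critical
Schr\"odinger map equation from $\R^2$ into $\Sp^2$. No symmetry is assumed.
We prove that degree zero data of energy less than $8\pi$ generate global
scattering solutions, and that the constant $8\pi$ is sharp. At arbitrary energy
we prove that generic data in every homotopy class are global, and that an open
dense set of degree zero data scatters. These results rest on corresponding
theorems for the focusing Davey--Stewartson II equation in $L^2$. The key
ingredients are a sharp bound and a codimension count for the zero modes of a
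Dirac operator.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Box := \partial_1^2-\partial_2^2$. Our subject is the Ishimori spin system \cite{Is}
\begin{equation}\label{IS}
\begin{cases}
\partial_t\phi = \phi\times\Box\phi+\partial_2\zeta\,\partial_1\phi+\partial_1\zeta\,\partial_2\phi\\
\Delta\zeta = 2\,\phi\cdot(\partial_1\phi\times\partial_2\phi)\\
\phi(x,0)=\phi_0(x)
\end{cases}
\end{equation}
where $\phi_0:\R^2\to\Sp^2\subset\R^3$ and $\nabla\zeta$ vanishes at infinity.
The flow conserves the energy and the degree,
\[
E(\phi):=\frac12\int_{\R^2}|\nabla\phi|^2\,dx,\qquad
\deg\phi:=\frac1{4\pi}\int_{\R^2}\phi\cdot(\partial_1\phi\times\partial_2\phi)\,dx .
\]
The scaling $\phi(x,t)\to\phi(\lambda x,\lambda^2t)$ preserves both \eqref{IS} and $E$,
so the problem is energy-critical. It shares its phase space, its energy and its scaling
with the Schr\"odinger map equation
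\begin{equation}\label{SM}
\partial_t\phi=\phi\times\Delta\phi ,
\end{equation}
and the two models have been studied side by side \cite{KN,BIK}.

For \eqref{SM}, global regularity at small energy is proved in \cite{BIKT}.
Smith \cite{Sm10,Sm11} extended it to subthreshold data that are small in a critical
Besov norm, and Dodson and Smith \cite{DS} showed that the $L^4$ norm of $\nabla\phi$
controls subthreshold solutions. Two large data questions lie behind this work.
The first is the strong threshold conjecture \cite[Conjecture 3]{Tat}: degree zero data with
$E<8\pi$ should be global and should scatter. The second is whether singularities are
exceptional at higher energy, as the codimension one blow-up of \cite{MRR} suggests.
The scattering half of the conjecture has recently been reported to fail for \eqref{SM}
\cite{We,CH}.

We do not resolve the regularity questions for \eqref{SM}. Our method uses a Lax pair
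and does not apply to that equation. What we do is answer both questions for \eqref{IS}.
For this system the local theory is found in \cite{So,KN,BIK}, and global results for small
data in \cite{So,Su96,BIK}. We know of no earlier general large data result with target $\Sp^2$.

We first fix the phase space. Let $H^\infty:=\bigcap_{\sigma\ge0}H^\sigma(\R^2)$ and
\[
\cX:=\{\phi\in C^\infty(\R^2;\Sp^2):\nabla\phi\in H^\infty\},\qquad
\cX_m:=\{\phi\in\cX:\deg\phi=m\},\quad m\in\Z .
\]
For $Q\in\Sp^2$, let $H^\infty_Q\subset\cX$ consist of the maps with $\phi-Q\in H^\infty$.
We give $\cX$ the energy metric
\[
d(\phi,\phi'):=\|\nabla\phi-\nabla\phi'\|_{L^2(\R^2)}+\|\phi-\phi'\|_{L^2(|x|<1)} .
\]
By the local theory \cite{BIK}, each $\phi_0\in\cX$ generates a unique maximal smooth
solution with $\nabla\phi\in C(I;H^\infty)$, and this solution continues as long as the Sobolev
norms of $\nabla\phi$ stay bounded. We say that $\phi$ \emph{scatters} if $I=\R$ and
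$\nabla\phi\in L^4(\R^2\times\R)$.

\begin{thm}[Threshold theorem]\label{T:threshold}
If $\phi_0\in\cX_0$ and $E_0:=E(\phi_0)<8\pi$, then the solution of \eqref{IS} is global and scatters, with
\[
\|\nabla\phi\|_{L^4(\R^2\times\R)}\lesssim\frac{\sqrt{E_0}}{8\pi-E_0}.
\]
For every $\varepsilon>0$ there is $\phi_0\in\cX_0\cap H^\infty_Q$ with $E(\phi_0)<8\pi+\varepsilon$
whose solution blows up in finite time.
\end{thm}

The next theorem has no restriction on the energy.

\begin{thm}[Generic regularity]\label{T:generic}
For every $m\in\Z$, the data whose solutions are global form a dense $G_\delta$ subset of $\cX_m$.
The data whose solutions scatter form an open dense subset of $\cX_0$.
\end{thm}

\begin{thm}[Uniform bounds]\label{T:uniform}
Suppose that $\phi$ scatters. Then for every integer $\sigma\ge0$,
\[
\sup_{t\in\R}\|\nabla\phi(t)\|_{\dot H^\sigma}\le C\,\|\nabla\phi_0\|_{\dot H^\sigma},
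\]
where $C$ depends only on $\sigma$, $E(\phi_0)$ and $\|\nabla\phi\|_{L^4}$.
In the Coulomb gauge of \S\ref{S:gauge}, the derivative fields converge in $H^\sigma$ to solutions of
$(i\partial_t+\Box)\psi=0$ as $t\to\pm\infty$. In particular $\|\nabla\phi(t)\|_{L^\infty}\to0$.
\end{thm}

The proofs begin, in \S\ref{S:gauge}, by lifting \eqref{IS} to the tangent bundle. In the Coulomb gauge
the holomorphic and antiholomorphic parts $q_\pm$ of $\nabla\phi$ decouple, and each solves the focusing
Davey--Stewartson II equation
\begin{equation}\label{DS}
(i\partial_t+\Box)q+8\,\cE(|q|^2)\,q=0,\qquad \cE:=\Box\Delta^{-1}.
\end{equation}
This gauge equivalence goes back to \cite{LS}; see also \cite{KN,BIK}.
Equation \eqref{DS} is $L^2$-critical and conserves the mass $\|q\|_{L^2}^2$. It has the stationary
lump solution \cite{APP}
\[
q_*(x)=\frac1{1+|x|^2},\qquad \|q_*\|_{L^2}^2=\pi .
\]
We say that $q$ scatters if it is global and belongs to $L^4(\R^2\times\R)$. The main work goes into
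the following result for the gauge field equation.

\begin{thm}\label{T:DS}
Consider \eqref{DS} with data $q_0\in L^2(\R^2)$.
\begin{enumerate}
\item If $\|q_0\|_{L^2}^2<\pi$, then $q$ scatters and
$\|q\|_{L^4}\lesssim\|q_0\|_{L^2}\,(\pi-\|q_0\|_{L^2}^2)^{-1}$.
\item The data whose solutions scatter form an open dense subset of $L^2(\R^2)$.
\item For every $\varepsilon>0$ there are Schwartz data of mass less than $\pi+\varepsilon$ that blow up in finite time.
\end{enumerate}
\end{thm}

The inverse scattering formalism for \eqref{DS} is due to Fokas and Ablowitz \cite{FA} and Beals and
Coifman \cite{BC}. For the defocusing sign it gives a large data theory \cite{Su94,Pe16}, completed in $L^2$
by Nachman, Regev and Tataru \cite{NRT}. For the focusing sign the underlying Dirac operator can have zero modes,
and the global results known to us require small data \cite{GS,Su94}. Ozawa \cite{Oz} found a blow-up solution of
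mass exactly $\pi$, which does not lie in $H^1$. Smoother explicit examples are given in \cite{Ta}, and numerical
ones in \cite{KS}. Perry \cite{Pe18} showed that suitable perturbations destroy the zero mode of the lump.
As far as we know, Theorem \ref{T:DS} is new.

The argument has three parts. In \S\ref{S:dirac} we bound the inverse of the Dirac operator up to the lump mass.
The inequality used is a planar form of B\"ar's eigenvalue estimate \cite{Ba}, and our proof of it is a version of
the quaternionic Pl\"ucker inequality of \cite{FLPP}. In \S\S\ref{S:transform}--\ref{S:flow} we show, at any mass,
that potentials without zero modes are preserved by the scattering transform and by the flow. The maximal function
estimate of \cite{NRT} then turns the absence of zero modes into an $L^4$ bound. In \S\ref{S:generic} we prove that
zero modes occur in codimension four. Spacetime has dimension three, so a generic solution never meets one.
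A related picture, in which a singularity corresponds to a surface in $\R^4$ passing through a point, appears in
Taimanov's examples \cite{Ta}. The proofs are assembled in \S\ref{S:main}.

\section{Gauge selection}\label{S:gauge}

Write $z=x_1+ix_2$, $\partial=\frac12(\partial_1-i\partial_2)$ and $\db=\frac12(\partial_1+i\partial_2)$, so that
$\Box=2(\partial^2+\db^2)$. Let
\[
\cC f(z):=\frac1\pi\int\frac{f(z')}{z-z'}\,dz',\qquad \bar\cC f:=\overline{\cC\bar f},\qquad \cB:=\partial\,\cC .
\]
Here $dz'$ is area measure, except in contour integrals. The operator $\cC$ inverts $\db$ and maps $L^{4/3}$ to $L^4$.
For real $f$ we have $\Re\cB f=\cE f$.

Let $\phi$ solve \eqref{IS}. Take a smooth orthonormal frame $(v,w)$ with $v\times w=\phi$ and put $\be=v+iw$.
For $\alpha\in\{1,2,t\}$ define
\[
\psi_\alpha:=\be\cdot\partial_\alpha\phi,\qquad A_\alpha:=w\cdot\partial_\alpha v,\qquad D_\alpha:=\partial_\alpha+iA_\alpha .
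\]
These satisfy
\begin{gather}
\partial_\alpha\phi=\Re(\bar\psi_\alpha\be),\qquad \partial_\alpha\be=-iA_\alpha\be-\psi_\alpha\phi,\label{frame}\\
D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad
\partial_\alpha A_\beta-\partial_\beta A_\alpha=\Im(\psi_\alpha\bar\psi_\beta).\label{curv}
\end{gather}
Set $\chi:=\zeta/2$. By \eqref{curv}, $\partial_1A_2-\partial_2A_1=-\Delta\chi$. We may therefore rotate the frame so that
\[
A_1=\partial_2\chi,\qquad A_2=-\partial_1\chi .
\]
This is the Coulomb gauge. At each time it is unique up to a constant rotation. Define
\[
q_\pm:=\tfrac14(\psi_1\mp i\psi_2).
\]
Then $|\nabla\phi|^2=8(|q_+|^2+|q_-|^2)$ and $\chi_{z\bar z}=|q_+|^2-|q_-|^2$, so
\begin{equation}\label{masses}
\|q_\pm\|_{L^2}^2=\tfrac18\big(E(\phi)\pm4\pi\deg\phi\big).
\end{equation}
The reflection $x_2\to-x_2$ preserves \eqref{IS} and \eqref{DS}. It reverses the degree and exchanges $q_+$ with $q_-$.

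\begin{prop}[Decoupling]\label{P:decouple}
After a rotation of the frame that depends only on $t$, both $q_+$ and $q_-$ solve \eqref{DS}.
\end{prop}

\begin{proof}
We have $\frac12(D_1-iD_2)=\partial-\chi_z$ and $\frac12(D_1+iD_2)=\db+\chi_{\bar z}$. Hence \eqref{curv} gives
\begin{equation}\label{compat}
(\db+\chi_{\bar z})q_+=(\partial-\chi_z)q_- .
\end{equation}
Equation \eqref{IS} reads $\psi_t=i(D_1\psi_1-D_2\psi_2)+2A_1\psi_1-2A_2\psi_2$, that is,
\begin{equation}\label{psit}
\psi_t=4iX,\qquad X:=(\partial+\chi_z)q_++(\db-\chi_{\bar z})q_- .
\end{equation}
By \eqref{curv}, $D_tq_+=2i(\partial-\chi_z)X$ and $D_tq_-=2i(\db+\chi_{\bar z})X$.
For each choice of sign, $\partial\pm\chi_z$ commutes with $\db\pm\chi_{\bar z}$. Using \eqref{compat} we find
\begin{equation}\label{Dtq}
D_tq_\pm=i\Box q_\pm+4i\Re(\pm\chi_{zz}-\chi_z^2)\,q_\pm .
\end{equation}
It remains to compute $A_t$. The curvature identity, followed by \eqref{compat}, yields
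\begin{align*}
-\tfrac14\db(A_t+i\chi_t)&=X\bar q_++\bar Xq_-\\
&=\partial\big(|q_+|^2+|q_-|^2\big)+\db\big(\chi_z^2+2i\Im(\bar q_+q_-)\big).
\end{align*}
So $A_t+i\chi_t+4\cB(|q_+|^2+|q_-|^2)+4\chi_z^2+8i\Im(\bar q_+q_-)$ is entire in $z$.
By \eqref{curv}, $\Delta\chi_t$ is the curl of an $L^2$ vector field. Thus $\nabla\chi_t\in L^2$, and then
$\nabla A_t\in L^2$. The entire function has its gradient in $L^2$, so it is constant in $z$.
A rotation depending only on $t$ removes the real part of this constant, and we obtain
\[
A_t=-4\,\cE\big(|q_+|^2+|q_-|^2\big)-4\Re\chi_z^2 .
\]
Insert this and $\Re\chi_{zz}=\cE(|q_+|^2-|q_-|^2)$ into \eqref{Dtq}. The result is \eqref{DS}.
\end{proof}

\begin{lem}\label{L:transfer}
Let $\phi\in\cX$ and let $\psi=(\psi_1,\psi_2)$ be taken in the Coulomb gauge.
\begin{enumerate}
\item For each integer $\sigma\ge0$, $\|\psi\|_{\dot H^\sigma}\sim\|\nabla\phi\|_{\dot H^\sigma}$, with constants depending
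on $\sigma$ and $E(\phi)$.
\item If $\phi^n\to\phi$ in $\cX$, then $\psi^n\to\psi$ in $L^2$ after multiplication by constant phases.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{frame}, $\nabla^\sigma\nabla\phi$ is a sum of bounded factors times products of terms
$\nabla^{a_i}\psi$ and $\nabla^{a_i}A$, where $\sum(a_i+1)=\sigma+1$. Each product contains a factor of $\psi$,
so $a_i<\sigma$ for the factors of $A$. Place the $i$th factor in $L^{p_i}$ with $p_i=2(\sigma+1)/(a_i+1)$.
The Gagliardo--Nirenberg inequality bounds $\|\nabla^{a_i}\psi\|_{L^{p_i}}$ by
$C(E)\|\psi\|_{\dot H^\sigma}^{(a_i+1)/(\sigma+1)}$.
For the factors of $A$ we have $2<p_i<\infty$, and
\[
\|\nabla^{a_i}A\|_{L^{p_i}}\lesssim\|\nabla^{a_i}\Delta\chi\|_{L^{2p_i/(p_i+2)}} .
\]
Since $\Delta\chi$ is quadratic in $\psi$, H\"older's inequality and Gagliardo--Nirenberg give the same bound for these.
The exponents sum to one. For the converse, expand $\nabla^\sigma(\be\cdot\nabla\phi)$ in the same way and use
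$\Delta\chi=\phi\cdot(\partial_1\phi\times\partial_2\phi)$.

(2) We have $\Delta\chi^n\to\Delta\chi$ in $L^1$, so $A^n\to A$ in $L^1_{loc}$. By \eqref{frame} the frames are bounded
in $W^{1,1}_{loc}$. Any subsequence has a further subsequence along which they converge almost everywhere.
The limit is a frame for $\phi$ that solves \eqref{frame} with connection $A$, so it is a constant rotation of $\be$.
Dominated convergence finishes the proof.
\end{proof}

We recall the standard $L^2$ theory of \eqref{DS}. It follows from the Strichartz estimate
$\|e^{it\Box}f\|_{L^4}\lesssim\|f\|_{L^2}$, its inhomogeneous form, and the boundedness of $\cE$ on $L^2$, by splitting time into
intervals on which the $L^4$ norm is small. See \cite{GS}, and \cite{TVZ} for the stability argument.

\begin{prop}\label{P:local}
Each $q_0\in L^2$ generates a unique maximal solution $q\in C(I;L^2)\cap L^4_{loc}(I;L^4)$ of \eqref{DS}, with conserved mass.
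Suppose that $\|q\|_{L^4(\R^2\times J)}\le L$ for some interval $0\in J\subset I$.
\begin{enumerate}
\item If $J=I$, then $I=\R$.
\item For integers $\sigma\ge0$, $\sup_J\|q\|_{\dot H^\sigma}\le C(L,\sigma)\|q_0\|_{\dot H^\sigma}$.
If $J=\R$ and $q_0\in H^\sigma$, then $e^{-it\Box}q(t)$ converges in $H^\sigma$ as $t\to\pm\infty$.
\item If $\|q_0'-q_0\|_{L^2}\le\varepsilon(L)$, then $q'$ exists on $J$ and
$\|q'-q\|_{L^4(\R^2\times J)}\le C(L)\|q_0'-q_0\|_{L^2}$.
\end{enumerate}
\end{prop}

If $q_0$ lies in the Schwartz space $\cS$, then the potential $\cE|q|^2$ lies in $C(I;H^\infty)$.
Weighted energy estimates then show that $q\in C^1(I;\cS)$.

\begin{cor}\label{C:reduce}
The lifespan of $\phi$ is the intersection of the lifespans of $q_+$ and $q_-$, and $\phi$ scatters if and only if both do.
Theorem \ref{T:uniform} holds. The sets
\[
U_\pm:=\{\phi_0\in\cX:q_\pm\text{ scatters}\},\qquad U_T:=\{\phi_0\in\cX:\phi\text{ exists on }[-T,T]\}
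\]
are open.
\end{cor}

\begin{proof}
Combine Propositions \ref{P:decouple} and \ref{P:local} with Lemma \ref{L:transfer} and the continuation criterion for \eqref{IS}.
\end{proof}

\section{The Dirac operator}\label{S:dirac}

\subsection{Definitions}

For $F,G\in\C^2$ set
\[
\ip FG:=F_1\bar G_1+F_2\bar G_2,\qquad jF:=(-\bar F_2,\bar F_1),\qquad \one:=(1,0).
\]
The map $j$ is antilinear, $j^2=-1$, and $\ip{jF}G=-\ip{jG}F$. In particular $\ip{jF}F=0$.
We study the Dirac equation
\begin{equation}\label{Dirac}
\db F=q\,jF .
\end{equation}
Its adjoint for the pairing $\Re\int\ip FG$ is
\begin{equation}\label{adj}
\partial G=q\,jG ,
\end{equation}
which says that $\bar G$ solves \eqref{Dirac} with potential $\bar q$.
Let $\Hq\cong\R^4$ be the real span of $SU(2)$, that is, the quaternions. These matrices commute with $j$, so they act on the
solutions of \eqref{Dirac} and of \eqref{adj}. For $a\neq0$ the map $h\mapsto ha$ is a bijection from $\Hq$ to $\C^2$.

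For $q\in L^2$ define
\[
K_qF:=\cC(q\,jF),\qquad F\in L^4(\C;\C^2).
\]
We have $\|K_q\|\lesssim\|q\|_{L^2}$, and approximating $q$ by test functions shows that $K_q$ is compact.
For $k\in\C$ and $t\in\R$ put
\[
e_k(z):=e^{i(kz+\bar k\bar z)}=e_z(k),\qquad \Gamma_tf(z):=e^{2it(z^2+\bar z^2)}f(z).
\]

\begin{defin}
A potential $q\in L^2$ is \emph{nondegenerate} if \eqref{Dirac} has no nonzero solution in $L^4$, or equivalently if $1-K_q$ is
invertible. It is \emph{regular} if $e_{-k}q$ is nondegenerate for every $k\in\C$. In that case we set
$\kappa(q):=\sup_k\|(1-K_{e_{-k}q})^{-1}\|$.
\end{defin}

By the Fredholm alternative, $q$ is degenerate if and only if \eqref{adj} has a nonzero solution in $L^4$.
The lump is degenerate, since $(\bar z,-1)/(1+|z|^2)$ solves \eqref{Dirac} with $q=q_*$.

Suppose that $q\in\cS$ is nondegenerate. For $N\ge0$ let $Y_N$ be the space of continuous functions with
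$\sup\langle z\rangle^{-N}|F|<\infty$. The operator $K_q$ maps $Y_N$ to $L^4$ and $L^4$ to $Y_0$. Therefore
\begin{equation}\label{YN}
(1-K_q)^{-1}=1+K_q+K_q(1-K_q)^{-1}K_q
\end{equation}
is bounded on $Y_N$. For a $\C^2$-valued polynomial $P(z)$ we write
\[
F^P:=(1-K_q)^{-1}P .
\]
This is the unique solution of \eqref{Dirac} with $F^P-P\to0$ at infinity. The difference $F^P-P$ is the Cauchy transform of a
Schwartz function. It therefore has an asymptotic expansion in powers of $1/z$, which may be differentiated.

\subsection{The sharp bound}

\begin{lem}\label{L:sub}
Let $q$ be smooth on a connected open set, and let $F\not\equiv0$ solve \eqref{Dirac} there. Then $F\neq0$ almost everywhere.
If the set is $\C$, $q\in\cS$, and $F=O(|z|^{-N})$ at infinity, then $\|q\|_{L^2}^2\ge\pi N$.
\end{lem}

\begin{proof}
From \eqref{Dirac} we get $\partial(jF)=-\bar qF$ and $\partial\db F=q_z\,jF-|q|^2F$. Hence
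\[
\partial|F|^2=\ip{\partial F}F,\qquad \partial\db|F|^2=|\partial F|^2-|q|^2|F|^2 .
\]
By the Cauchy--Schwarz inequality, $\partial\db\log(|F|^2+\varepsilon)\ge-|q|^2$ for every $\varepsilon>0$.
So $\log|F|^2+U$ is subharmonic whenever $\partial\db U=|q|^2$. It is therefore finite almost everywhere.
For $q\in\cS$ take
\[
U=\frac2\pi\log|\cdot|*|q|^2=\frac2\pi\|q\|_{L^2}^2\log|z|+O(1)\qquad(|z|\to\infty).
\]
If $\|q\|_{L^2}^2<\pi N$, the subharmonic function tends to $-\infty$ at infinity. This contradicts the maximum principle.
\end{proof}

\begin{prop}\label{P:sharp}
For $0\le V\in L^2$ let $\lambda(V)$ be the norm of $T_V:=V^{1/2}\cC V^{1/2}$ on $L^2$.
\begin{enumerate}
\item $\lambda(V)\le\|V\|_{L^2}/\sqrt\pi$.
\item If $\|q\|_{L^2}^2<\pi$, then $q$ is regular and $\kappa(q)\lesssim(\pi-\|q\|_{L^2}^2)^{-1}$.
\item For each $\varepsilon>0$ there is a degenerate $q\in C_0^\infty$ with $\|q\|_{L^2}^2<\pi+\varepsilon$.
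\end{enumerate}
\end{prop}

\begin{proof}
The operator $T_V$ is compact and depends continuously on $V\in L^2$. For (1) we may thus assume that $0\neq V\in C_0^\infty$.
Choose unit vectors with $T_Vf=\lambda g$ and $T_V^*g=\lambda f$, where $\lambda=\lambda(V)$ and $T_V^*=-V^{1/2}\bar\cC V^{1/2}$. Put
\[
F_1:=-\cC(V^{1/2}\bar g),\qquad F_2:=\cC(V^{1/2}f).
\]
Then $V^{1/2}\bar F_1=\lambda f$ and $V^{1/2}F_2=\lambda g$. So $F$ is a nonzero solution of \eqref{Dirac} with $q=V/\lambda$, and
$F=O(|z|^{-1})$. Lemma \ref{L:sub} gives $\|V\|_{L^2}^2\ge\pi\lambda^2$.

For (2), let $V=|q|$ and $\Theta F:=(q/|q|)\,jF$, with $\Theta=0$ where $q=0$. Then
\[
K_q^n=\cC V^{1/2}\,\Theta\,(T_V\Theta)^{n-1}\,V^{1/2},\qquad\text{so}\qquad
\|K_q^n\|\lesssim\|q\|_{L^2}\,\lambda(V)^{n-1}.
\]
The same bound holds for $e_{-k}q$. Sum the Neumann series and use (1).

Since $q_*$ is degenerate, the last bound shows that $\lambda(q_*)\ge1$. Take $0\le V\in C_0^\infty$ close to $q_*$ in $L^2$.
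By the proof of (1), $V/\lambda(V)$ is degenerate. Its mass is less than $\pi+\varepsilon$, which proves (3).
\end{proof}

\subsection{Two criteria for nondegeneracy}

\begin{lem}\label{L:osc}
Let $q\in L^2$. Then $\Gamma_tq$ is regular for all large $|t|$. If $q$ is regular, then $\kappa$ is bounded on an $L^2$ neighborhood of $q$,
which consists of regular potentials. If $\Gamma_tq$ is regular for every $t$, then $\sup_t\kappa(\Gamma_tq)<\infty$.
\end{lem}

\begin{proof}
Write $e_{-k}\Gamma_tq=e^{i\theta}q$ and $K=K_{e^{i\theta}q}$. Then
\[
K^2=-(\cC q)\,e^{i\theta}\,(\bar\cC\bar q)\,e^{-i\theta},
\]
and $\cC q$, $\bar\cC\bar q$ are compact on $L^4$. For $h\in\cS$ the integral $\int e^{i\theta}h$ is the value of a free solution at a
point determined by $(t,k)$. It tends to zero as $|t|+|k|\to\infty$. So multiplication by $e^{i\theta}$ tends to zero weakly, and $\|K^2\|\to0$.
Thus $(1-K)^{-1}=(1+K)(1-K^2)^{-1}$ is bounded outside a compact set of parameters. On that set we use the norm continuity of $K$ in $(t,k)$.
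The statement about neighborhoods follows from $\|K_q-K_{q'}\|\lesssim\|q-q'\|_{L^2}$.
\end{proof}

\begin{lem}\label{L:dual}
Let $q\in\cS$. Suppose that for each integer $N\ge0$ there is a solution of \eqref{Dirac} of the form $F=az^N+o(|z|^N)$ with $a\ne0$.
Then $q$ is nondegenerate.
\end{lem}

\begin{proof}
Otherwise \eqref{adj} has a nonzero solution $G\in L^4$. Then $G=\bar\cC(q\,jG)$ has an asymptotic expansion in powers of $1/\bar z$.
By Lemma \ref{L:sub}, applied to $\bar G$, the expansion is not trivial. So $G=g\,\bar z^{-N-1}+O(|z|^{-N-2})$ for some $N\ge0$ and $g\neq0$.
Acting by $\Hq$, we may take $a=g$. Now
\[
\Re\,\db\ip FG=\Re\big(\ip{q\,jF}G+\ip F{q\,jG}\big)=0 .
\]
Integrating over large discs gives
\[
0=\lim_{R\to\infty}\Re\frac1{2i}\oint_{|z|=R}\ip FG\,dz=\pi|g|^2,
\]
a contradiction.
\end{proof}

\subsection{From spinors to maps}

For $F\in\C^2\setminus\{0\}$ let
\[
[F]:=|F|^{-2}\big(2\bar F_1F_2,\ |F_1|^2-|F_2|^2\big)\in\Sp^2\subset\C\times\R .
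\]
The action of $SU(2)$ on $F$ rotates $[F]$. Transport the standard frame at $[\one]$ by the element of $SU(2)$ that takes $\one$ to $F/|F|$.
For a nowhere vanishing function $F$, this gives a frame along $\phi=[F]$ with
\begin{equation}\label{spin}
\psi_\alpha=\frac{2\ip{\partial_\alpha F}{jF}}{|F|^2},\qquad
A_\alpha=-\frac{2\Im\ip{\partial_\alpha F}F}{|F|^2}.
\end{equation}
By invariance it suffices to check \eqref{spin} at $F=\one$, where it is immediate.

\begin{lem}\label{L:lift}
Let $q\in\cS$ be nondegenerate and let $P$ have degree $m\ge0$. Suppose that $F=F^P$ has no zeros. Then $[F]\in\cX_m$, the frame above is a
Coulomb frame with $\chi=\log|F|^2$, and
\[
q_-=q,\qquad q_+=|F|^{-2}\ip{\partial F}{jF}.
\]
Moreover, if $q'\to q$ in $\cS$ and $P'\to P$ among polynomials of degree at most $m$, then the corresponding $F'$ eventually has no zeros, and
$[F']\to[F]$ in $\cX$.
\end{lem}

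\begin{proof}
Since $\ip{\db F}F=0$, \eqref{spin} gives $\frac i2(A_1+iA_2)=\db\log|F|^2$ and the formulas for $q_\pm$. At infinity $F=z^m(a+O(1/z))$, and this
may be differentiated. So $\nabla\log|F|\to0$, all derivatives of $[F]$ are $O(\langle z\rangle^{-2})$, and
$\int\Delta\log|F|^2=4\pi m$. These bounds are uniform for $(q',P')$ near $(q,P)$, and $F'\to F$ in $Y_m$ and in $C^1_{loc}$.
The last claim follows by dominated convergence.
\end{proof}

\section{The scattering transform}\label{S:transform}

Let $q\in\cS$ be regular. Let $\mu(\cdot,k)$ be the solution $F^{\one}$ for the potential $e_{-k}q$, and define
\[
\cT q(k):=\frac1\pi\int e_k\,\bar q\,\mu_1\,dz,\qquad\text{so that}\qquad
\mu_2=\frac{\overline{\cT q(k)}}z+O(|z|^{-2}).
\]
The algebra in the next proof is classical \cite{FA,BC}. The point for us is that $\cT q$ is again regular, with no smallness assumption.

\begin{prop}\label{P:T}
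The set of regular potentials in $\cS$ is open, and $\cT$ is a continuous map of this set into itself. It satisfies
$\cT\cT q=q$ and $\|\cT q\|_{L^2}=\|q\|_{L^2}$. Moreover $\nu:=(\mu_1,\,ie_{-k}\bar\mu_2)$ satisfies
\begin{equation}\label{kside}
\db_k\nu=(e_{-z}\cT q)\,j\nu,\qquad \nu=\one+O(|k|^{-1})\quad\text{uniformly in }z .
\end{equation}
\end{prop}

\begin{proof}
Openness follows from Lemma \ref{L:osc}. Put $r=\cT q$.

\emph{Step 1: bounds.} Let $\cC_k:=e_{-k}\bar\cC e_k$. This is convolution with $e_{-k}/(\pi\bar z)$, and it inverts $\partial+ik$.
The equation for $\mu$ becomes
\[
\nu=\one+L_k\nu,\qquad L_k\nu:=\big(i\,\cC(q\nu_2),\ i\,\cC_k(\bar q\nu_1)\big).
\]
The operator $L_k$ is complex linear, and it is conjugate to $K_{e_{-k}q}$ by a pointwise isometry. By \eqref{YN} and Lemma \ref{L:osc},
$(1-L_k)^{-1}$ is bounded on each $Y_N$, uniformly in $k$. Differentiating the kernel $b$ times in $k$ produces growth of order at most $|z|^{b-1}$.
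So $k\mapsto L_k$ is $C^b$ as an operator on $Y_b$, with uniformly bounded derivatives. The commutator of $L_k$ with a derivative in $z$ has the
same form as $L_k$, with $q$ differentiated. By induction,
\[
|\nabla_z^a\nabla_k^b\nu|\lesssim_{a,b}\langle z\rangle^b .
\]
Thus $\bar q\nu_1$ and its $k$-derivatives are bounded in $\cS$ as functions of $z$. Integrating by parts in the definition of $r$ gives $r\in\cS$.
These bounds are locally uniform in $q$, and $r(k)$ is continuous in $q$ for each $k$. Bounded subsets of $\cS$ are precompact, so $\cT$ is continuous.

Next, $k\nu_2=\bar q\nu_1+i\partial\nu_2$. Hence $\nu_2$ and all its $z$-derivatives are $O(|k|^{-1})$, and the same is then true of
$\nu_1-1=i\,\cC(q\nu_2)$. Using the identity again, $k\nu_2\to\bar q$ as $k\to\infty$.

\emph{Step 2: the equation in $k$.} We have $(\db_k\cC_k)h=-\frac i\pi e_{-k}\int e_kh$. Therefore
\[
(1-L_k)\,\db_k\nu=r(k)\,(0,e_{-k}).
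\]
Conjugating the equation for $\nu$ gives $(1-L_k)(e_{-k}j\nu)=(0,e_{-k})$. This proves \eqref{kside}.

\emph{Step 3: $r$ is regular.} By \eqref{kside}, the function $e^{ikz}\nu$ solves $\db_kF=r\,jF$. This equation does not involve $z$, so we may
differentiate its solution in $x_1$. It follows that, for each fixed $z$,
\[
(\partial_1+ik)^N\nu=(ik)^N\one+O(|k|^{N-1})
\]
solves the Dirac equation in $k$ with potential $e_{-z}r$. Lemma \ref{L:dual} shows that $e_{-z}r$ is nondegenerate.

\emph{Step 4: inversion.} By \eqref{kside}, $\nu(z,\cdot)$ is the solution $F^{\one}$ for $e_{-z}r$. Since $k\nu_2\to\bar q$,
\[
q(z)=\cT r(z)=\frac1\pi\int e_k(z)\,\bar r(k)\,\mu_1(z,k)\,dk .
\]
By Fubini's theorem, $\int|r|^2$ and $\int|q|^2$ are both equal to $\frac1\pi\iint e_k\,\bar q\,\bar r\,\mu_1$.
\end{proof}

Let $\hat q(k):=\frac1\pi\int e_{-k}q$, which is a unitary normalization of the Fourier transform. Let $M$ be the Hardy--Littlewood maximal operator.
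The following estimate is taken from \cite{NRT}. We include the proof in order to track the constant.

\begin{lem}\label{L:max}
For regular $q\in\cS$,
\[
|\cT q(k)|\lesssim\big(1+\kappa(q)\|q\|_{L^2}^2\big)\,M\hat q(k).
\]
\end{lem}

\begin{proof}
Let $f=e_{-k}q$. Split $\cC f$ smoothly at frequency $\Lambda$. The low frequency part is bounded by
$\int_{|\xi|\lesssim\Lambda}|\xi|^{-1}|\hat q(k+\xi)|\,d\xi\lesssim\Lambda\,M\hat q(k)$. The high frequency part has kernel
$O(|z|^{-1}\langle\Lambda z\rangle^{-2})$, so it is bounded by $\Lambda^{-1}Mq(z)$. The same holds for $\bar\cC f$.
Optimizing in $\Lambda$ at each point, we get
\[
\|\cC f\|_{L^4}^2+\|\bar\cC f\|_{L^4}^2\lesssim\|q\|_{L^2}\,M\hat q(k).
\]
Now $\mu-\one=(1-K_f)^{-1}(0,\cC f)$, so $\|\mu_2\|_{L^4}\le\kappa(q)\|\cC f\|_{L^4}$. Also $\bar\mu_1-1=-\bar\cC(\bar f\mu_2)$. Therefore
\[
\big|\overline{\cT q(k)}-\hat q(k)\big|=\frac1\pi\Big|\int(\bar\cC f)\,\bar f\mu_2\Big|
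\lesssim\kappa(q)\,\|q\|_{L^2}^2\,M\hat q(k).
\]
Finally $|\hat q|\le M\hat q$, since $\hat q$ is continuous.
\end{proof}

\section{Bounds along the flow}\label{S:flow}

In this section $q\in C^1(I;\cS)$ is a maximal solution of \eqref{DS}. The second half of the Lax pair is
\[
\cM F:=2i\big(\partial^2F+\alpha F+q_{\bar z}\,jF-q\,\db jF\big),\qquad \alpha:=2\cB|q|^2 .
\]
This operator commutes with $\Hq$. At infinity $\alpha$ has an expansion in powers of $1/z$, starting with $z^{-2}$.

\begin{lem}\label{L:Lax}
Suppose that $F$ is smooth and solves \eqref{Dirac} at each time. Then $\partial_tF-\cM F$ also solves \eqref{Dirac}.
If moreover $\partial_tF=\cM F$ and $F(t)$ is as in Lemma \ref{L:lift} for each $t$, then $[F]$ solves \eqref{IS}.
\end{lem}

\begin{proof}
Write $\cM F=2iW$. Using $\partial(jF)=-\bar qF$ and $\db\alpha=2\partial|q|^2$, we compute
\begin{align*}
\db W&=(q_{zz}+q_{\bar z\bar z}+\alpha q)\,jF+q(\partial\bar q)F-|q|^2\partial F-q\,\db^2jF,\\
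jW&=\db^2jF+\bar\alpha\,jF-(\partial\bar q)F+\bar q\,\partial F .
\end{align*}
Hence
\[
(\db-qj)\cM F=2i(\db W+q\,jW)=\big(i\Box q+8i\,\cE(|q|^2)q\big)jF=q_t\,jF=(\db-qj)\partial_tF .
\]
For the second claim, note that $\ip{\partial^2F}{jF}=\partial\ip{\partial F}{jF}=\partial(|F|^2q_+)$ and $\ip{\db jF}{jF}=\db|F|^2$.
With $\chi=\log|F|^2$, formula \eqref{spin} for $\psi_t$ then becomes \eqref{psit}. In the Coulomb gauge this is \eqref{IS}.
\end{proof}

\begin{prop}\label{P:evolve}
Suppose that $q(0)$ is nondegenerate. Then $q(t)$ is nondegenerate for all $t\in I$. For each polynomial $P_0$ there are polynomials $P(t)$,
with $P(0)=P_0$ and with the same leading term, such that $F=F^{P(t)}$ solves $\partial_tF=\cM F$ on $I$.

If $q(0)$ is regular, then $q(t)$ is regular for all $t\in I$, and
\begin{equation}\label{linear}
\cT q(t)=\Gamma_t\,\cT q(0).
\end{equation}
\end{prop}

\begin{proof}
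Let $[\alpha P]_+$ be the polynomial part of the expansion of $\alpha P$. Solve the linear ordinary differential equation
\[
\partial_tP=2i\big(\partial^2P+[\alpha P]_+\big),\qquad P(0)=P_0
\]
on $I$. The right side lowers the degree by two, so the leading term is constant. Let $J$ be the largest interval containing $0$ on which $q(t)$ is
nondegenerate. It is open. On $J$ put $F=F^{P(t)}$. Then $\partial_tF-\cM F$ solves \eqref{Dirac} and is $O(|z|^{-1})$, so it vanishes.

Suppose that $t_0\in I$ is an endpoint of $J$, and take $P_0=z^N\one$. Interior elliptic estimates for \eqref{Dirac} on unit discs give
$\|\cM F\|_{Y_N}\lesssim\|F\|_{Y_N}$, uniformly up to $t_0$. By Gronwall's inequality $F(t)$ is bounded in $Y_N$. It is then Lipschitz in $t$,
and it converges as $t\to t_0$. The limit satisfies $F=P(t_0)+K_{q(t_0)}F$, so it is a solution with leading term $z^N\one$.
Since $N$ is arbitrary, Lemma \ref{L:dual} shows that $q(t_0)$ is nondegenerate. Hence $J=I$.

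For $P_0=\one$ we have $P(t)=\one$ and $\partial_tF=\cM F=O(|z|^{-2})$. So the coefficient of $1/z$ in $F_2$ is conserved.
Now apply these conclusions to the Galilean image
\[
e^{2it(k^2+\bar k^2)}\,(e_{-k}q)(z+4tk,t),
\]
which also solves \eqref{DS}. Translations and constant phases preserve nondegeneracy. Translations leave the coefficient of $1/z$ unchanged, and a
phase multiplies it by the same phase. We conclude that $e_{-k}q(t)$ stays nondegenerate and that
$e^{2it(k^2+\bar k^2)}\,\overline{\cT q(t)(k)}$ is constant.
\end{proof}

\begin{cor}\label{C:life}
Let $q_0\in\cS$ be regular and put $r=\cT q_0$.
\begin{enumerate}
\item If $\Gamma_{t_0}r$ is not regular, then $t_0\notin I$.
\item If $\Gamma_tr$ is regular for every $t\in\R$, then $q$ scatters, and
\[
\|q\|_{L^4(\R^2\times\R)}\lesssim\Big(1+\|q_0\|_{L^2}^2\sup_t\kappa(\Gamma_tr)\Big)\|q_0\|_{L^2}.
\]
\end{enumerate}
\end{cor}

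\begin{proof}
For $t\in I$, Propositions \ref{P:T} and \ref{P:evolve} show that $\Gamma_tr$ is regular and that $q(t)=\cT\Gamma_tr$. This gives (1).
In case (2) the supremum is finite by Lemma \ref{L:osc}. Since $\widehat{\Gamma_tr}=e^{-it\Box}\hat r$, Lemma \ref{L:max} gives
\[
|q(z,t)|\lesssim\Big(1+\|q_0\|_{L^2}^2\sup_t\kappa(\Gamma_tr)\Big)\,M\big(e^{-it\Box}\hat r\big)(z).
\]
The maximal and Strichartz inequalities yield the bound on $\R^2\times I$. Then $I=\R$ by Proposition \ref{P:local}.
\end{proof}

\section{Generic potentials}\label{S:generic}

The transversality that we need comes from the following fact.

\begin{lem}\label{L:trans}
Let $q\in L^2$ be smooth away from the origin. Let $\Phi,G\in L^4$ be nonzero solutions of \eqref{Dirac} and \eqref{adj}, respectively.
Then $\ip{j\Phi}G$ does not vanish identically.
\end{lem}

\begin{proof}
Suppose that it does. Away from the origin,
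\[
\partial\ip G\Phi=q\ip{jG}\Phi+\bar q\ip G{j\Phi}=0 .
\]
So $\ip G\Phi$ is antiholomorphic on $\C\setminus\{0\}$. It lies in $L^2$, and hence it is zero. Thus $G$ is orthogonal to both $\Phi$ and $j\Phi$,
which forces $|G||\Phi|=0$. But Lemma \ref{L:sub} shows that neither factor vanishes on a set of positive measure.
\end{proof}

\begin{prop}\label{P:Baire}
Let $\beta$ be a function of modulus one that is smooth away from the origin. The set of $r\in\cS$ for which $\beta\,\Gamma_tr$ is regular for every
$t\in\R$ is residual in $\cS$.
\end{prop}

\begin{proof}
Let $\omega=(t,k)\in\R^3$ and $\varrho(r,\omega):=\beta\,e_{-k}\Gamma_tr$. This is a $C^1$ map from $\cS\times\R^3$ to $L^2$. The operator
\[
\cD(r,\omega):=\db-\varrho j:\ \{F\in L^4:\db F\in L^{4/3}\}\to L^{4/3}
\]
is Fredholm of index zero. For $n\ge1$, let $Z_n$ be the set of $(r,\omega)$ for which its kernel has real dimension $n$.
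We must show that the projection of each $Z_n$ to $\cS$ is meager.

Fix $(r_0,\omega_0)\in Z_n$ and write $\cD_0$ for the operator there. Let $W$ be the space of $L^4$ solutions of the adjoint equation.
It is the annihilator of the range of $\cD_0$, and it has dimension $n$. Since $\Hq$ acts on $W$, we have $n\ge4$.

Fix complements to the kernel and to the range of $\cD_0$, and a nonzero $\Phi\in\ker\cD_0$. For $(r,\omega)$ near $(r_0,\omega_0)$ there is a unique
$\Phi'$ in the first complement such that $\cD(\Phi+\Phi')$ lies in the second. Define $f(r,\omega)\in W^*$ by
\[
f(r,\omega)(G):=\Re\int\ip{\cD(\Phi+\Phi')}G .
\]
This is the usual Lyapunov--Schmidt reduction, and $f$ is $C^1$. Near the base point, $\ker\cD$ projects injectively into $\ker\cD_0$.
On $Z_n$ this projection is onto, so $f$ vanishes on $Z_n$.

The derivative of $f$ at the base point in a direction $h\in C_0^\infty$ is
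\[
G\longmapsto-\Re\int\varrho(h,\omega_0)\,\ip{j\Phi}G .
\]
If a nonzero $G$ were annihilated for all complex-valued $h$, then $\ip{j\Phi}G$ would vanish identically. Lemma \ref{L:trans} excludes this.
So the derivative is onto $W^*$. Choose $h_1,\dots,h_n$ that are mapped to a basis, and write $a\cdot h=\sum a_ih_i$.

Take a closed neighborhood $U$ of $r_0$ and a compact ball $B$ around $\omega_0$, so small that $\partial_af(r+a\cdot h,\omega)|_{a=0}$ is invertible on a
neighborhood of $U\times B$. For fixed $r\in U$ and small $a$, the zero set of $(a,\omega)\mapsto f(r+a\cdot h,\omega)$ is a $C^1$ manifold of dimension three.
Since $n\ge4$, its projection to $a\in\R^n$ has measure zero. It follows that the closed set
\[
\{r\in U:f(r,\omega)=0\text{ for some }\omega\in B\}
\]
has empty interior. The space $\cS\times\R^3$ is second countable, so countably many such sets cover the projection of $Z_n$.
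\end{proof}

\begin{cor}\label{C:good}
There is a dense set $\cG\subset\cS$ of regular potentials with the following properties. If $q_0\in\cG$, then the solution $q$ of \eqref{DS} scatters,
and the solution $F^{\one}$ associated with $q(t)$ has no zeros for any $t\in\R$.
\end{cor}

\begin{proof}
Apply Proposition \ref{P:Baire} with $\beta=1$ and with $\beta(k)=\bar k/k$. By Baire's theorem the intersection of the two sets is dense in $\cS$.
It consists of regular potentials, so these are dense. Let $\cG$ be the image of the intersection under $\cT$. By Proposition \ref{P:T}, $\cG$ is dense.
Scattering follows from Corollary \ref{C:life}.

Let $r=\cT q_0$ and suppose that $F^{\one}(z,t)=0$. Then the function $\nu(z,\cdot)$ of Proposition \ref{P:T}, formed from $q(t)$, vanishes at $k=0$.
So $\nu/k$ is a nonzero element of $L^4$. By \eqref{kside} and \eqref{linear} it solves the Dirac equation in $k$ with potential
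$(\bar k/k)\,e_{-z}\Gamma_tr$. This contradicts the choice of $r$.
\end{proof}

\section{Proofs of the main theorems}\label{S:main}

Theorem \ref{T:uniform} was obtained in Corollary \ref{C:reduce}. We now prove the other three.

\begin{proof}[Proof of Theorem \ref{T:DS}]
(1) Let $q_0\in\cS$ have mass less than $\pi$. By Proposition \ref{P:sharp} it is regular. By Proposition \ref{P:T}, each $\Gamma_t\cT q_0$ has the same
mass as $q_0$. So Proposition \ref{P:sharp} and Corollary \ref{C:life} give the stated bound. For general $q_0\in L^2$, approximate by Schwartz data.
The $L^4$ bounds are uniform, and Proposition \ref{P:local}(3) applies.

(2) The set is open by Proposition \ref{P:local}(3), and it contains the dense set $\cG$.

(3) By Proposition \ref{P:sharp}(3) there is a degenerate $r\in C_0^\infty$ of mass less than $\pi+\varepsilon$. By Lemma \ref{L:osc}, $\Gamma_{-T}r$ is regular
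for some $T>0$. Put $q_0:=\cT\Gamma_{-T}r$. This is a regular Schwartz function with the same mass as $r$, and $\Gamma_T\cT q_0=r$ is not regular.
By Corollary \ref{C:life}(1), the solution does not exist up to time $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:threshold}]
In degree zero, \eqref{masses} gives $\|q_\pm\|_{L^2}^2=E_0/8<\pi$. The first assertion follows from Theorem \ref{T:DS}(1) and Corollary \ref{C:reduce}.

For the second, take $q_0$ from the proof of Theorem \ref{T:DS}(3), with mass less than $\pi+\varepsilon/8$. Choose $k$ so large that $\mu(\cdot,k)$ has no zeros
and $\cT q_0(k)=0$. This is possible by \eqref{kside} and because $\cT q_0$ has compact support. Let $\phi_0=[\mu(\cdot,k)]$. By Lemma \ref{L:lift},
$\phi_0\in\cX_0$ and $q_-(0)=e_{-k}q_0$. By \eqref{masses}, $E(\phi_0)<8\pi+\varepsilon$. Since $\mu_2=O(|z|^{-2})$, we have $\phi_0\in H^\infty_Q$ with $Q=[\one]$.
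Any other $Q$ is reached by a rotation. The solution $q_-$ is a Galilean image of the one with data $q_0$, so it blows up in finite time.
By Corollary \ref{C:reduce}, so does $\phi$.
\end{proof}

\begin{rem}
Scattering already fails at $E=8\pi$. The function
\[
F=\big(1-\bar z\,q_*,\ e^{\bar z-z}q_*\big)
\]
has no zeros and solves \eqref{Dirac} with $q=e^{\bar z-z}q_*$. By \eqref{spin}, $[F]\in H_Q^\infty$ has degree zero and energy $8\pi$, and its field $q_-$
evolves as a traveling lump.
\end{rem}

It remains to prove Theorem \ref{T:generic}. We first show that a dense set of maps comes from nondegenerate potentials.

\begin{lem}\label{L:dense}
Let $m\ge0$. Up to rotations of $\Sp^2$, the maps $[F^P]$ with $q\in C_0^\infty$ nondegenerate, $\deg P=m$, and $F^P$ nowhere zero are dense in $\cX_m$.
\end{lem}

\begin{proof}
Maps that are constant outside a disc are dense in $\cX_m$. To see this, choose a large circle on which the map has small oscillation and small energy,
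and interpolate to a constant. So let $\phi\in\cX_m$ equal $[\one]$ outside a disc. It has a smooth nowhere vanishing lift $N$. Outside the disc $N$ is a scalar
multiple of $\one$, with winding number $m$. Multiplying by a nowhere vanishing function, we arrange that $N=z^m\one$ outside a larger disc $\Omega$.

For $c\in\C^2$ and $\theta\in[0,1]$ set
\[
N_\theta:=\theta N+(1-\theta)(z^m\one+c).
\]
If $N_\theta(z)=0$, then $\theta<1$ and $c=-z^m\one-\frac\theta{1-\theta}N(z)$. Such $c$ form a null set in $\R^4$. Fix $c$ outside this set.
Then no $N_\theta$ has a zero, and $[N_\theta]\to\phi$ in $\cX$ as $\theta\to1$.

Write $\db N_\theta=a_\theta N_\theta+b_\theta\,jN_\theta$. The coefficients are smooth and supported in $\bar\Omega$. With $g=\cC a_\theta$, the function
$F=e^{-g}N_\theta$ solves \eqref{Dirac} with
\[
q_\theta:=e^{\bar g-g}\,b_\theta\in C_0^\infty .
\]
We have $[F]=[N_\theta]$. Outside $\Omega$ the function $F$ is holomorphic, with a pole of order $m$ at infinity.
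The potential $q_\theta\in L^2$ is real analytic in $\theta\in[0,1]$, and $q_\theta=0$ at $\theta=0$. By the analytic Fredholm theorem, $q_\theta$ is nondegenerate
for all but finitely many $\theta$. For these $\theta$ we have $F=F^P$, where $P$ is the polynomial part of $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:generic}]
By reflection we may assume that $m\ge0$. Let $[F^P]$ be as in Lemma \ref{L:dense}. By Lemma \ref{L:lift} and Corollary \ref{C:good}, an arbitrarily small change of this
map allows us to assume that its potential $q_0$ belongs to $\cG$. Then $q_-(0)=q_0$, so the map belongs to $U_-$. Hence $U_-$ is dense in $\cX_m$.

If $m=0$, reflection shows that $U_+$ is dense in $\cX_0$ as well. Both sets are open by Corollary \ref{C:reduce}. So $U_+\cap U_-\cap\cX_0$, which is the set of
scattering data in $\cX_0$, is open and dense.

Now let $m\ge0$ be arbitrary, and keep $q_0\in\cG$. The solution $q$ is global. By Proposition \ref{P:evolve}, $F^P$ and $F^{\one}$ extend to global solutions of
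\eqref{Dirac} and of $\partial_tF=\cM F$. So does
\[
F_h:=F^P+hF^{\one},\qquad h\in\Hq .
\]
By Corollary \ref{C:good}, $F^{\one}$ has no zeros. For each $(z,t)$ there is therefore exactly one $h$ with $F_h(z,t)=0$, and it depends smoothly on $(z,t)\in\R^3$.
These values of $h$ form a null set in $\Hq\cong\R^4$. So there are arbitrarily small $h$ for which $F_h$ has no zeros on $\C\times\R$.
By Lemmas \ref{L:lift} and \ref{L:Lax}, $[F_h]$ is then a global solution of \eqref{IS} in $\cX_m$, and its data converge to $[F^P]$ as $h\to0$.
Thus the data with global solutions are dense in $\cX_m$. They form the set $\cX_m\cap\bigcap_{T\in\mathbb{N}}U_T$, which is a $G_\delta$ by Corollary \ref{C:reduce}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APP} V. A. Arkadiev, A. K. Pogrebkov, and M. C. Polivanov, \emph{Inverse scattering transform method and soliton solutions for Davey--Stewartson II equation}, Phys. D \textbf{36} (1989), 189--197.

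\bibitem{Ba} C. B\"ar, \emph{Lower eigenvalue estimates for Dirac operators}, Math. Ann. \textbf{293} (1992), 39--46.

\bibitem{BC} R. Beals and R. R. Coifman, \emph{The spectral problem for the Davey--Stewartson and Ishimori hierarchies}, in Nonlinear Evolution Equations: Integrability and Spectral Methods, Manchester Univ. Press, 1990.

\bibitem{BIK} I. Bejenaru, A. D. Ionescu, and C. E. Kenig, \emph{On the stability of certain spin models in $2+1$ dimensions}, J. Geom. Anal. \textbf{21} (2011), 1--39.

\bibitem{BIKT} I. Bejenaru, A. D. Ionescu, C. E. Kenig, and D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. \textbf{173} (2011), 1443--1506.

\bibitem{CH} P.-H. Chung and D. Han, \emph{Nonscattering relative solitary waves below $4\pi$ for two-dimensional Schr\"odinger maps}, arXiv:2612.05966.

\bibitem{DS} B. Dodson and P. Smith, \emph{A controlling norm for energy-critical Schr\"odinger maps}, Trans. Amer. Math. Soc. \textbf{367} (2015); arXiv:1302.3879.

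\bibitem{FLPP} D. Ferus, K. Leschke, F. Pedit, and U. Pinkall, \emph{Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue estimates and energy estimates of harmonic $2$-tori}, Invent. Math. \textbf{146} (2001), 507--593.

\bibitem{FA} A. S. Fokas and M. J. Ablowitz, \emph{On the inverse scattering transform of multidimensional nonlinear equations related to first-order systems in the plane}, J. Math. Phys. \textbf{25} (1984), 2494--2505.

\bibitem{GS} J.-M. Ghidaglia and J.-C. Saut, \emph{On the initial value problem for the Davey--Stewartson systems}, Nonlinearity \textbf{3} (1990), 475--506.

\bibitem{Is} Y. Ishimori, \emph{Multi-vortex solutions of a two-dimensional nonlinear wave equation}, Progr. Theoret. Phys. \textbf{72} (1984), 33--37.

\bibitem{KN} C. E. Kenig and A. R. Nahmod, \emph{The Cauchy problem for the hyperbolic-elliptic Ishimori system and Schr\"odinger maps}, Nonlinearity \textbf{18} (2005), 1987--2009.

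\bibitem{KS} C. Klein and N. Stoilov, \emph{Numerical study of blow-up mechanisms for Davey--Stewartson II systems}, Stud. Appl. Math. \textbf{141} (2018), 89--112.

\bibitem{LS} V. D. Lipovskii and A. V. Shirokov, \emph{Example of gauge equivalence of multidimensional integrable equations}, Funct. Anal. Appl. \textbf{23} (1989), 225--226.

\bibitem{MRR} F. Merle, P. Rapha\"el, and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. \textbf{193} (2013), 249--365.

\bibitem{NRT} A. Nachman, I. Regev, and D. Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. \textbf{220} (2020), 395--451.

\bibitem{Oz} T. Ozawa, \emph{Exact blow-up solutions to the Cauchy problem for the Davey--Stewartson systems}, Proc. Roy. Soc. London Ser. A \textbf{436} (1992), 345--349.

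\bibitem{Pe16} P. A. Perry, \emph{Global well-posedness and long-time asymptotics for the defocussing Davey--Stewartson II equation in $H^{1,1}(\C)$}, J. Spectr. Theory \textbf{6} (2016), 429--481.

\bibitem{Pe18} P. A. Perry, \emph{Soliton solutions and their (in)stability for the focusing Davey--Stewartson II equation}, with an appendix by R. Brown, Nonlinearity \textbf{31} (2018).

\bibitem{Sm10} P. Smith, \emph{Conditional global regularity of Schr\"odinger maps: subthreshold dispersed energy}, Anal. PDE \textbf{6} (2013), 601--686.

\bibitem{Sm11} P. Smith, \emph{Global regularity of critical Schr\"odinger maps: subthreshold dispersed energy}, arXiv:1112.0251.

\bibitem{So} A. Soyeur, \emph{The Cauchy problem for the Ishimori equations}, J. Funct. Anal. \textbf{105} (1992), 233--255.

\bibitem{Su94} L.-Y. Sung, \emph{An inverse scattering transform for the Davey--Stewartson II equations, I--III}, J. Math. Anal. Appl. \textbf{183} (1994).

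\bibitem{Su96} L.-Y. Sung, \emph{The Cauchy problem for the Ishimori equation}, J. Funct. Anal. \textbf{139} (1996), 29--67.

\bibitem{Ta} I. A. Taimanov, \emph{The Moutard transformation for the Davey--Stewartson II equation and its geometrical meaning}, Math. Notes \textbf{110} (2021), 754--766.

\bibitem{TVZ} T. Tao, M. Visan, and X. Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. \textbf{20} (2008), 881--919.

\bibitem{Tat} D. Tataru, \emph{Schr\"odinger maps}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (2012), Expos\'e IX.

\bibitem{We} X. Wei, \emph{Non-scattering Schr\"odinger maps below the harmonic-map energy}, arXiv:2612.00980.

\end{thebibliography}

\end{document}
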